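\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathrm X}
\newcommand{\mZ}{\mathrm Z}
\newcommand{\mL}{\mathrm L}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\pr}{pr}

\title[Systems with generalized discrete spectrum]{On the isomorphism problem for systems with generalized discrete spectrum}
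\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Systems with discrete spectrum form the first stage of the transfinite hierarchy of systems with generalized discrete spectrum, or distal systems. We determine the exact stage at which their isomorphism problem becomes as hard as possible: isomorphism of ergodic systems of height at most $\alpha$ is a complete orbit equivalence relation if and only if $\alpha>\omega$. In particular, the isomorphism problem for arbitrary measure-preserving transformations, ergodic or not, is Borel reducible to the one for ergodic distal transformations of height $\omega+1$. The construction also shows that every Polish group is a quotient of the centralizer of an ergodic distal transformation.
\end{abstract}

\maketitle

In \cite{vN}, von Neumann asked for a classification of measure-preserving systems up to isomorphism. The model for an answer is the Halmos--von Neumann theorem \cite{HvN}, by which ergodic systems with discrete spectrum correspond to countable subgroups of the circle. Kwiatkowski \cite{Kw} removed the ergodicity assumption, and Edeko \cite{Ed} did so by means of topological models and bundles of group rotations. In another direction, Zimmer \cite{Z1,Z2} and Furstenberg \cite{Fu} studied extensions with relatively discrete spectrum. Iterating such extensions yields the systems with \emph{generalized discrete spectrum}, also called \emph{distal} systems. The number of steps needed is the \emph{height}, and every countable ordinal occurs as a height \cite{BF}. Since each step is described by a cocycle into a compact group, one may hope that distal systems are easier to classify than general ones. This article determines the heights for which that hope is justified.

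Classification problems are compared by Borel reducibility. Among the orbit equivalence relations of Polish groups there are \emph{complete} ones, to which all others reduce. An example is homeomorphism of compact metric spaces \cite{Zi}. For measure-preserving systems, the main earlier results are the following.
\begin{itemize}
\item For ergodic systems with discrete spectrum, isomorphism is equivalent to equality of countable sets of reals (Foreman and Louveau, see \cite[Theorem 50]{Fo}).
\item Ergodic systems of height two cannot be classified by countable structures (Hjorth \cite{Hj}). Neither can generic transformations (Foreman and Weiss \cite{FW}).
\item Isomorphism of ergodic transformations is not a Borel relation (Foreman, Rudolph and Weiss \cite{FRW}).
\end{itemize}
These results do not identify the complexity of the general problem. Sabok conjectured that it is complete \cite[Section 4.1]{OP}, and the same is asked for ergodic transformations in \cite[Section 1.3]{OP}. Completeness of topological conjugacy of minimal systems was recently shown in \cite{DDS}.

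We prove that \emph{isomorphism of ergodic systems of height at most $\alpha$ is complete if and only if $\alpha>\omega$} (Theorem \ref{main}). This contains both statements from \cite{OP} and locates their cause much more precisely. Neither weak mixing nor entropy is needed to produce the full difficulty of the isomorphism problem. Systems of finite height and their inverse limits, which include all pro-nilsystems, are strictly easier to classify than general systems. One further two-point extension already makes the problem complete.

Both directions depend on one quantity. A product of $j$ independent bits is nonzero with probability $2^{-j}$, and we use such products as transfer functions in a tower of height about $j$. Conversely, we show that in height $k$ the underlying phenomenon cannot occur below a scale that is exponentially small in $k$.

Section \ref{sec:prelim} collects the known results we use. In Section \ref{sec:codes}, an arbitrary orbit equivalence relation is converted into a relation between sequences of sets. Section \ref{sec:real} realizes that relation by distal systems. Section \ref{sec:obst} establishes the obstruction up to height $\omega$ and ends with the main theorem.

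\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Probability spaces are standard, transformations are invertible, and identities between measurable maps hold almost everywhere. The group $\Aut(\mu)$ acts on $\mL^2(\mu)$ by $h\varphi=\varphi\circ h^{-1}$ and carries the strong operator topology. A \emph{Markov operator} is a positivity preserving operator that fixes the constants and preserves the integral. Markov operators commuting with a transformation correspond to its self-joinings.

We let $\N=\{0,1,\dots\}$. The permutation group $\Sym(\Omega)$ of a countable set carries the topology of pointwise convergence. Sets are identified with their $\F_2$-valued indicator functions, so that $x+x'$ is the symmetric difference.

\subsection{Orbit equivalence relations}
An equivalence relation $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $f$ with $x\mathrel{E}y\Leftrightarrow f(x)\mathrel{E'}f(y)$. The orbit equivalence relation of a Borel action of a Polish group on a standard Borel space is \emph{complete} if every such relation is Borel reducible to it.

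Let $G_0$ be the isometry group of the Urysohn space. Every Polish group is a closed subgroup of $G_0$ \cite{Us}. By a theorem of Vershik \cite[Theorem 2.9]{Pe}, $G_0$ has finite subgroups $L_1\subset L_2\subset\cdots$ with dense union. There is a continuous action of $G_0$ on a compact metric space $K$ into which every Borel $G_0$-space embeds equivariantly \cite[Theorem 2.6.6]{BK}. Its orbit equivalence relation is complete by the Mackey--Hjorth theorem \cite[Theorem 2.3.5]{BK}, and every closed subgroup of $G_0$ is the stabilizer of a point of $K$. We fix $G_0$, $L_n$ and $K$ throughout.

\subsection{Systems with generalized discrete spectrum}
We refer to \cite{Fu,Z1,Z2} for the following. Let $(\X,T)$ be ergodic. Let $\mZ_0$ be the trivial factor, let $\mZ_{\alpha+1}$ be the largest factor with relatively discrete spectrum over $\mZ_\alpha$, and take joins at limit ordinals. The system has \emph{height at most $\alpha$} if $\mZ_\alpha=\X$. This holds in particular if it is built by a tower of compact group extensions of length $\alpha$.

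For an integer $k\ge1$, a \emph{$k$-module} is a closed subspace of $\mL^2(\mZ_k)$ invariant under $T^{\pm1}$ and under multiplication by $\mL^\infty(\mZ_{k-1})$. We need three standard facts.

\begin{itemize}
\item[(M1)] The space $\mL^2(\mZ_k)$ is an orthogonal sum of irreducible $k$-modules of finite rank, each isomorphism type having finite multiplicity. Hence the projections onto $k$-modules are the projections in a product of matrix algebras, and they form a strongly compact set.

\item[(M2)] An irreducible $k$-module $\M$ of rank $d$ consists of the sections of a field of $d$-dimensional Hilbert spaces over $\mZ=\mZ_{k-1}$, with fiberwise inner product $\langle\xi,\zeta\rangle_{\mZ}=\E[\xi\bar\zeta\mid\mZ]$. Call $\xi$ \emph{bounded} if $\langle\xi,\xi\rangle_{\mZ}$ is. For bounded $\xi,\xi'\in\M$, the Ces\`aro means of the operator fields $v\mapsto\langle v,T^m\xi'\rangle_{\mZ}\,T^m\xi$ converge boundedly almost everywhere to $d^{-1}\langle\xi,\xi'\rangle\,\mathrm{Id}$. Indeed, the limit is invariant, hence scalar, and has trace $\langle\xi,\xi'\rangle$.

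\item[(M3)] For countable $\alpha$, the projection onto $\mL^2(\mZ_\alpha)$ is a Borel function of $T$, cf.\ \cite{BF}. This follows by induction, since $\mL^2(\mZ_{\alpha+1})^\perp$ is the common kernel of the forms $\xi\mapsto\lim_M\frac1M\sum_{m<M}\|\E[T^mf\cdot\bar\xi\mid\mZ_\alpha]\|^2$, with $f$ in a countable dense set of bounded functions.
\end{itemize}

By (M3), the ergodic transformations of height at most $\alpha$ of a fixed non-atomic space form a Borel set $\mathcal D_\alpha\subset\Aut(\mu)$. Isomorphism on $\mathcal D_\alpha$ is the orbit equivalence relation of the conjugation action.

\section{Sequences of sets}\label{sec:codes}

Let $J$ be the set of pairs $(u,i)$, where $u$ is a finite tuple of natural numbers and $i\in\N$. The group $\Sym(\N)$ acts on $J$ through the entries of $u$. A \emph{code} is a sequence $x=(x_j)_{j\ge2}$ of subsets of $J$. This section proves the following.

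\begin{theorem}\label{codes}
There are a Borel map $\kappa\mapsto x(\kappa)$ from $K$ to the codes, a Borel subgroup $H\subset\Sym(\N)$ and a Borel homomorphism $\varpi\colon H\to G_0$ with these properties.
\begin{itemize}
\item[(a)] If $g\kappa=\kappa'$, there is $\sigma\in H$ with $\varpi(\sigma)=g$ and $|\sigma x_j(\kappa)+x_j(\kappa')|\le4(j+1)$ for all $j$.
\item[(b)] If $\sigma\in\Sym(\N)$ and $|\sigma x_j(\kappa)+x_j(\kappa')|\le4^j$ for all large $j$, then $\sigma\in H$ and $\varpi(\sigma)\kappa=\kappa'$.
\end{itemize}
\end{theorem}

\subsection{Passing to a permutation group}
As in \cite{Zi}, we begin by adjoining isolated points to $K$.

\begin{lemma}\label{cover}
There are a Polish group $G$ having finite subgroups $\Lambda_1\subset\Lambda_2\subset\cdots$ with dense union, a continuous homomorphism $\pr\colon G\to G_0$, a continuous action of $G$ on a countable discrete set $V$, and a Borel map $\kappa\mapsto A_\kappa\subset V$ such that
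\[
g\kappa=\kappa'\iff g=\pr(\gamma)\text{ for some $\gamma\in G$ with }\gamma A_\kappa=A_{\kappa'}.
\]
\end{lemma}

\begin{proof}
Choose finite, $L_n$-invariant, $1/n$-dense sets $V_n\subset K$. Put $V=\bigcup_nV_n\times\{1/n\}$ and let $K^+$ be the compact space $(K\times\{0\})\cup V$. Let $\Lambda_m\subset G_0\times\operatorname{Homeo}(K^+)$ consist of the pairs $(g,\sigma)$ such that $g\in L_m$, and $\sigma$ permutes each $V_n$ and acts as $g$ on $K$ and on $V_n$ for $n>m$. Let $G$ be the closure of $\bigcup_m\Lambda_m$ and $\pr$ the first projection. Let $\kappa_n$ be the first point of $V_n$ nearest to $\kappa$, and let $A_\kappa=\{(\kappa_n,1/n):n\ge1\}$.

Each $\gamma\in G$ acts on $K$ as $\pr(\gamma)$, and $\kappa_n\to\kappa$. This gives the implication from right to left. Conversely, let $g\kappa=\kappa'$ and choose $g_n\in L_n$ with $g_n\to g$. Let $\sigma$ act on $K$ as $g$, and on $V_n$ as $g_n$ followed by the transposition of $g_n\kappa_n$ and $\kappa'_n$. The uniform distance between $\sigma$ and $g$ on $V_n$ tends to zero. So $\sigma$ is a homeomorphism, and $\sigma A_\kappa=A_{\kappa'}$. Replacing $g$ by $g_m$, and $\sigma$ by $g_m$ outside $V_1,\dots,V_m$, gives elements of $\Lambda_m$ converging to $(g,\sigma)$.
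\end{proof}

\subsection{Walls}
Next we cover $G$ by a group in which distances are measured by counting. Covers of Polish groups by completions of free groups were constructed by Ding \cite{Di}. Our counting argument is modeled on hyperplanes in cube complexes \cite{Sa}.

\begin{construction}\label{walls}
Let $\|\gamma\|\le1$ be the distance from $\gamma$ to $1$ in a compatible left-invariant metric on $G$. Put $U_0=G$ and $\Lambda_0=\{1\}$. For $l\ge1$ choose an open neighborhood $U_l$ of $1$ that is invariant under conjugation by $\Lambda_l$, and whose elements satisfy $\|\gamma\|\le8^{-l}$ and fix the first $l$ points of $V$.

A \emph{letter} is a triple $t=(l,m,\gamma)$ with $0\le l<m$ and $\gamma\in U_l\cap\Lambda_m$. Its \emph{type} is the interval $(l,m]$, its \emph{level} is $l$, and $\pi(t)=\gamma$. For $\lambda\in\Lambda_l$ let $t^\lambda=(l,m,\lambda^{-1}\gamma\lambda)$. Write $s\prec t$ if the type of $s$ lies entirely to the left of the type of $t$. Define
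\[
F=\big\langle\,\text{letters}\ \big|\ s^{-1}ts=t^{\pi(s)}\text{ whenever }s\prec t\,\big\rangle.
\]
Then $\pi$ extends to a homomorphism $F\to G$. There is also a homomorphism $\pi_l\colon F\to\Lambda_l$ which agrees with $\pi$ on letters of type contained in $(0,l]$ and kills all other letters.

An \emph{edge} is a pair $(f,t)$ of an element of $F$ and a letter. It leads from $f$ to $ft$. A \emph{wall} is a class of the equivalence relation generated by
\[
(f,s)\sim(ft,s),\qquad (f,t)\sim(fs,t^{\pi(s)})\qquad(s\prec t).
\]
Walls have types and levels, and $F$ acts on the countable set $W$ of walls by left multiplication. A word in the letters and their inverses describes a path starting at $1$, and \emph{crosses} the walls of the edges of this path. Let $a(f)\subset W$ be the set of walls crossed an odd number of times by a word for $f$. This is well defined because the relators cross every wall an even number of times, and
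\[
a(ff')=a(f)+f\,a(f').
\]
Give a wall of level $l$ the weight $8^{-l}$, and let $\operatorname{wt}(a)$ be the total weight of $a\subset W$. Finally, let $F_k$ be the subgroup generated by the letters of level at least $k$.
\end{construction}

\begin{lemma}\label{deletion}
For $f\in F$ one has $\|\pi(f)\|\le\operatorname{wt}(a(f))$, and $a(f)=\emptyset$ only for $f=1$. If $f$ has minimal word length in $fF_k$, then $a(f)\subset a(ff')$ for all $f'\in F_k$.
\end{lemma}

\begin{proof}
Fix a type $I=(l,m]$, and let $F^I$ be generated by the letters whose types are disjoint from $I$. The relations give two facts.
\begin{itemize}
\item[(i)] If $t$ has type $I$ and $z$ is a word in letters of types disjoint from $I$, then $t^{\pm1}z=z'(t^{\pi_l(z)})^{\pm1}$ for a word $z'$ with the same sequence of types as $z$.
\item[(ii)] If $(f,t)\sim(f',t')$ are edges of type $I$, then $f^{-1}f'$ and $(ft)^{-1}f't'$ lie in $F^I$, and $t'=t^{\pi_l(f^{-1}f')}$.
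\end{itemize}

Suppose a word crosses some wall twice. Take two crossings of a common wall at minimal distance. They bound a subword $t^{\epsilon}z\,t'^{\epsilon'}$ with $t,t'$ of one type $I$, and the word $t^\epsilon z$ crosses distinct walls. If $\epsilon=\epsilon'$, then $t^\epsilon z\in F^I$ by (ii). This is impossible because $a(t^\epsilon z)$ contains a wall of type $I$. So $\epsilon'=-\epsilon$, and (ii) gives $z\in F^I$ and $t'=t^{\pi_l(z)}$, since $\pi_l$ kills $t$ and $t'$. Every wall crossed by $z$ belongs to $a(z)$, so all letters of $z$ have types disjoint from $I$. By (i), $t^\epsilon$ can be moved across $z$, and it then cancels against $t'^{-\epsilon}$.

Thus a shortest word crosses no wall twice. Since $\|\pi(t)\|\le8^{-l}$ for a letter of level $l$, the first two assertions follow.

For the last one, concatenate a shortest word for $f$ with a word for $f'$ that is shortest among the words in letters of level at least $k$. Suppose the result crosses a wall twice, and consider $t^\epsilon z\,t'^{-\epsilon}$ as above. By minimality, $t$ lies in the first word and $t'$ in the second. Then $t$ has level at least $k$ and can be moved to the end of the first word. This contradicts the minimality of $f$ in $fF_k$. Hence all walls crossed are distinct, and $a(f)\subset a(ff')$.
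\end{proof}

\begin{proof}[Proof of Theorem \ref{codes}]
Let $F$ act on
\[
\Omega=V\sqcup(W\times\F_2)\sqcup\bigsqcup_kF/F_k,
\]
through $\pi$ on $V$, and by $f(w,e)=(fw,e+a(f)(fw))$ on $W\times\F_2$. The action is faithful by Lemma \ref{deletion}. Identify $\Omega$ with $\N$, and let $P$ be the closure of $F$ in $\Sym(\Omega)$. Every $h\in P$ permutes $W$, preserving levels, and the same formula defines $a(h)\subset W$. Put
\[
H=\{h\in P:\operatorname{wt}(a(h))<\infty\}.
\]
Give $H$ the topology generated by pointwise convergence and the pseudometric $\operatorname{wt}(a(h)+a(h'))$. It is a second countable topological group, being a subgroup of the semidirect product of the group of sets of finite weight with $P$. Its open sets are Borel in $\Sym(\Omega)$.

\emph{$F$ is dense in $H$.} If all letters of a word $f$ precede a letter $t$, then $f^{-1}tf$ is a letter of the same type as $t$. Consequently:
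\begin{equation}\label{deep}
\text{each point of $\Omega$ is fixed by all letters of sufficiently high level.}
\end{equation}
For $h\in H$, let $f_k$ be a shortest element of the coset $h\cdot F_k\in F/F_k$. Then $h$ is a pointwise limit of elements of $f_kF_k$. By \eqref{deep}, $f_k\to h$ pointwise. By Lemma \ref{deletion}, $a(f_k)\subset a(h)$. Dominated convergence gives $f_k\to h$ in $H$.

By Lemma \ref{deletion}, $\pi$ is continuous on $F\subset H$. As $G$ is Polish, $\pi$ extends to a continuous homomorphism $H\to G$, and each $h\in H$ acts on $V$ as $\pi(h)$. Put $\varpi=\pr\circ\pi$.

\emph{Every $\gamma\in G$ is $\pi(h)$ for some $h\in H$ such that $a(h)$ has at most two walls of each level.} The elements lying in $\Lambda_mU_m$ for infinitely many $m$ form a dense $G_\delta$ set, so every element of $G$ is a product of two of them. It suffices to lift such an element $\gamma$ with at most one wall of each level.

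Start with $l_0=0$ and $\gamma_0=1$. Since the $U_l$ are open and shrink to $1$, we can choose $l_{i+1}>l_i$ and $\gamma_{i+1}\in\Lambda_{l_{i+1}}$ with
\[
\gamma_{i+1}^{-1}\gamma\in U_{l_{i+1}},\qquad\gamma_i^{-1}\gamma_{i+1}\in U_{l_i}.
\]
Let $t_i=(l_i,l_{i+1},\gamma_i^{-1}\gamma_{i+1})$ and $f_i=t_0\cdots t_{i-1}$. Both $t_i$ and $f_it_if_i^{-1}$ are letters of level $l_i$. By \eqref{deep}, $f_i$ and $f_i^{-1}$ converge pointwise. Also, $a(f_{i+1})$ arises from $a(f_i)$ by adding one wall of level $l_i$. So $f_i$ converges in $H$ to the required lift.

\emph{The codes.} List $A_\kappa$, viewed as a set of $1$-tuples, and all orbits of $P$ on finite tuples as $R_1(\kappa),R_2(\kappa),\dots$. We do so in an order independent of $\kappa$, with each occurring infinitely often. Define
\[
x_j(\kappa)=\big(\{(w,0):w\in W\text{ of level}\le j\}\times\{0\}\big)\cup\bigcup_{i\ge1}R_i(\kappa)\times\{i\}.
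\]
Suppose $\sigma x_j(\kappa)+x_j(\kappa')$ is finite. Then $\sigma R_i(\kappa)=R_i(\kappa')$ for all $i$. Since $P$ is closed, this says that $\sigma\in P$ and $\sigma A_\kappa=A_{\kappa'}$. For any $\sigma$ with these two properties, $|\sigma x_j(\kappa)+x_j(\kappa')|$ is twice the number of walls of level at most $j$ in $a(\sigma)$. Now (a) follows from Lemma \ref{cover} and the lifting property. Assertion (b) follows from Lemma \ref{cover} and $\sum_j4^j8^{-j}<\infty$.
\end{proof}

\section{Realization}\label{sec:real}

We first associate to each code an action of an infinite-dimensional vector space over $\F_2$, and then convert it into a single transformation.

\subsection{Actions built from multilinear forms}
Let $J_n\subset J$ be the finite set of pairs $(u,i)$ in which $i$, the length of $u$ and the entries of $u$ are at most $n$. Put $I=\{(n,w):n\in\N,\ w\in J_n\}$, and call $n$ the \emph{time} of $(n,w)$. The compact group
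\[
\Sigma=\prod_n\Sym(\{0,\dots,n\})
\]
acts on $I$ by $s(n,w)=(n,s_nw)$. A product of finite symmetric groups plays a similar role in \cite{DDS}.

\begin{construction}\label{system}
A tuple $p\in(I\cup\{*\})^j$ is \emph{admissible} if any two of its entries with the same time coincide. It is \emph{full} if it has no star. Let $\mathcal X$ be a product of copies of $\F_2$, with the product measure $\nu$. It has one coordinate $b_*$ and, for each $j\ge2$, a separate \emph{block} of coordinates
\[
y^i_e,\quad\eta^i_w,\quad z_e,\quad\theta_w,\quad b_p .
\]
Here $1\le i\le j$, $e\in I$, $w\in J$, and $p$ is an admissible $j$-tuple other than $(*,\dots,*)$. We suppress the block index. In every block we put $b_{(*,\dots,*)}=b_*$, $b_p=0$ for inadmissible $p$, and $\beta_e=b_{(e,\dots,e)}$.

Given a code $x$, define the following maps for each block $j$, each $e=(n,w)\in I$, each $1\le i\le j$ and each full admissible $j$-tuple $v$. Coordinates not mentioned are unchanged.
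\begin{itemize}
\item $Y^i_e$ adds $1$ to $y^i_e$ and to $\eta^i_w$. For every $p$ with $p_i=*$, it adds $b_{p'}$ to $b_p$, where $p'$ is $p$ with its $i$th entry replaced by $e$.
\item $B_v$ adds $\prod_{i:\,p_i=*}y^i_{v_i}$ to $b_p$, for every $p$ obtained from $v$ by replacing any set of entries by stars. If $v=(e,\dots,e)$, it also adds $z_e$ to $\theta_w$.
\item $Z_e$ adds $1$ to $z_e$ and adds $\beta_e+x_j(w)$ to $\theta_w$.
\end{itemize}
In addition, let $\iota$ add $1$ to $b_*$.

These are commuting measure-preserving involutions. To see this, regard $(b_p)$ as a $j$-fold tensor. The map $Y^i_e$ applies $c\mapsto c+c_e\delta_*$ in the $i$th slot, and $B_v$ adds
\[
\bigotimes_{i=1}^j\big(\delta_{v_i}+y^i_{v_i}\delta_*\big).
\]
The effect of $Y^i_e$ on this tensor is the same as that of adding $1$ to $y^i_e$, so $Y^i_e$ and $B_v$ commute. Moreover, each map changes $\eta^i_w$ and $\theta_w$ exactly as it changes the formal sums
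\begin{equation}\label{formal}
\sum_ny^i_{(n,w)}\qquad\text{and}\qquad\sum_nz_{(n,w)}\big(\beta_{(n,w)}+x_j(w)\big).
\end{equation}
The remaining commutation relations follow at once.

Let $N$ be the $\F_2$-vector space with these symbols as a basis, and let $\mathcal X_x$ be the resulting $N$-system. The group $\Sigma$ acts on $N$ by permuting the indices $e$ and $v$ and fixing $\iota$.
\end{construction}

Informally, $b_*$ is a value of the divergent series $\sum_j\sum_vb_v\,y^1_{v_1}\cdots y^j_{v_j}$, and the $b_p$ are its partial derivatives.

\begin{lemma}\label{ergodic}
The $N$-system $\mathcal X_x$ is ergodic.
\end{lemma}

\begin{proof}
Let $\Phi\in\mL^2(\nu)$ be invariant. We use the following observation. Let $\tau$ be a measure-preserving homeomorphism and $t_n\in N$. Let $E_n$ be events of a fixed probability $c>0$ that depend on coordinates leaving every finite set. Suppose each cylinder function $f$ satisfies $f\circ t_n=f\circ\tau$ on $E_n$ for large $n$. Then $\Phi\circ\tau=\Phi$, because independence gives
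\[
c\|f\circ\tau-f\|^2\le\|f\circ t_n-f\|^2\le4\|\Phi-f\|^2.
\]

By $\iota$-invariance, $\Phi$ does not depend on $b_*$. Taking $t_n=Z_{(n,w)}$ and $E_n=\{\beta_{(n,w)}\ne x_j(w)\}$ shows that it depends on no $\theta_w$.

Next we eliminate the $b_p$ of a block by downward induction on the number of stars. If $p$ has stars, fill them with entries of distinct times tending to infinity, obtaining full tuples $v$. Use $B_v$ and the event that $y^i_{v_i}=1$ at all filled positions. The resulting $\tau$ adds $1$ to $b_p$ and otherwise changes only coordinates with more stars. If $p$ is full, use $B_p$ itself.

Finally, $Z_e$ eliminates $z_e$, the maps $Y^i_{(n,w)}$ with $n\to\infty$ eliminate $\eta^i_w$, and then $Y^i_e$ eliminates $y^i_e$.
\end{proof}

\begin{definition}
A \emph{twisted isomorphism} $\mathcal X_x\to\mathcal X_{x'}$ is a pair $(s,S)\in\Sigma\times\Aut(\nu)$ with $S\circ t=s(t)\circ S$ for all $t\in N$. Here $N$ acts according to $x$ on the domain and according to $x'$ on the range.
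\end{definition}

\begin{proposition}\label{twisted}
Let $x$ and $x'$ be codes.
\begin{itemize}
\item[(a)] If $\sigma\in\Sym(\N)$ and $|\sigma x_j+x'_j|\le4(j+1)$ for all $j$, there is a twisted isomorphism $(s,S)\colon\mathcal X_x\to\mathcal X_{x'}$ with $s_n\to\sigma$ pointwise.
\item[(b)] If $(s,S)\colon\mathcal X_x\to\mathcal X_{x'}$ is a twisted isomorphism, then $s_n$ converges pointwise to some $\sigma\in\Sym(\N)$, and $|\sigma x_j+x'_j|\le4^j$ for all large $j$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) First suppose that $x'=\sigma x$. Choose $s\in\Sigma$ with $s_n\to\sigma$, so that for each $w\in J$ we have $s_nw=\sigma w$ for large $n$. Denote the coordinates of the image point by primes. Put $y'^{\,i}_{se}=y^i_e$, $z'_{se}=z_e$, $b'_{sp}=b_p$ and
\[
\eta'^{\,i}_{\sigma w}=\eta^i_w+\sum_n\big(y^i_{(n,w)}+y'^{\,i}_{(n,\sigma w)}\big),\qquad
\theta'_{\sigma w}=\theta_w+\sum_n\big(q_{(n,w)}+q'_{(n,\sigma w)}\big).
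\]
Here $q$ and $q'$ are the terms of the second sum in \eqref{formal} for the two systems, and terms with an index outside $I$ are zero. The terms cancel for large $n$. So this defines a measure-preserving bijection $S$, and $(s,S)$ is a twisted isomorphism by \eqref{formal}.

It remains to treat $\sigma=\mathrm{id}$. Let $a_j=x_j+x'_j$, and let $\mathbf 1_w$ be the indicator of the elements of $I$ with second entry $w$. Let $S$ add to the tensor $(b_p)$ of block $j$ the tensor
\[
\sum_{w\in a_j}\ \bigotimes_{i=1}^j\big(\mathbf 1_w+\eta^i_w\delta_*\big),
\]
which is supported on admissible tuples. The common coordinate $b_*$ receives
\[
\sum_j\sum_{w\in a_j}\eta^1_w\cdots\eta^j_w .
\]
This sum has only finitely many nonzero terms almost surely, since $\sum_j4(j+1)2^{-j}<\infty$. The map $S$ preserves $\nu$. It commutes with $Y^i_e$ for the same reason that $B_v$ does, and it clearly commutes with $B_v$ and $\iota$. It adds $a_j(w)$ to $\beta_{(n,w)}$, and therefore intertwines the two versions of $Z_{(n,w)}$. So $(1,S)$ is a twisted isomorphism.

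(b) Write $\partial_tf=f\circ t+f$ for $\F_2$-valued $f$. In each block, $\beta_{se}\circ S+\beta_e$ is $N$-invariant, and hence equal to a constant $c_e$.

Fix a block $j$ and $w'\in J$. Choose a cylinder function $f$ that agrees with $\theta_{w'}\circ S$ outside a set of measure less than $1/100$. Let $D_w$ be the change in $f$ caused by adding $1$ to $\theta_w$. For all large $n$ and all $e=(n,w)\in I$, the function $f$ depends on neither $z_e$ nor $\beta_e$. Applying $\partial_{Z_e}$, we get
\[
\mathbf 1[s_nw=w']\,\big(\beta_e+c_e+x'_j(w')\big)=\big(\beta_e+x_j(w)\big)D_w
\]
outside a set of measure less than $1/50$, with $D_w$ independent of $\beta_e$. If $s_nw\ne w'$, this forces $\nu(D_w=1)<1/25$. If $s_nw=w'$, it forces $c_e=x_j(w)+x'_j(w')$ and $\nu(D_w=1)>24/25$. As $D_w$ does not depend on $n$, the sequence $s_n^{-1}w'$ is eventually constant. The same argument applies to $(s^{-1},S^{-1})$. Thus $s_n\to\sigma\in\Sym(\N)$, and for each $w$
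\begin{equation}\label{constants}
c_{(n,w)}=x_j(w)+x'_j(\sigma w)\quad\text{for all large }n.
\end{equation}

Now consider $u=b_*\circ S+b_*$. In block $j$, let $N_i\cong\F_2^{J_n}$ be spanned by the $Y^i_{(n,w)}$, for a fixed $n$. We have $\partial_{Y^1_{e_1}}\cdots\partial_{Y^j_{e_j}}b_*=b_{(e_1,\dots,e_j)}$, and a tuple whose entries all have time $n$ is admissible only if it is constant. Hence
\[
\partial_{t_1}\cdots\partial_{t_j}u=\sum_{w\in J_n}c_{(n,w)}\,t_1(w)\cdots t_j(w)\qquad(t_i\in N_i).
\]
Let $m_k$ be the average of $\int(-1)^{\partial_{t_1}\cdots\partial_{t_k}u}\,d\nu$ over $t_1\in N_1,\dots,t_k\in N_k$. If $C$ is the number of $w\in J_n$ with $c_{(n,w)}=1$, then
\[
m_j=(1-2^{1-j})^C.
\]
For real $f$, the average of $\langle f\circ t,f\rangle$ over a finite group is at least $(\int f)^2$. So $m_{k+1}\ge m_k^2$, as for the Gowers norms.

Since $u$ is $\iota$-invariant, it is a limit in measure of functions of finitely many blocks that do not involve $b_*$. Therefore $m_1\ge1/2$ for all large $j$, uniformly in $n$. For these $j$ we obtain $(1-2^{1-j})^C\ge2^{-2^{j-1}}$, so $C\le4^j$. Let $n\to\infty$ and use \eqref{constants}.
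\end{proof}

\subsection{Passing to a single transformation}
We use a Rokhlin cocycle extension, cf.\ \cite{LL}, of the odometer $u\mapsto u+1$ on the $2$-adic integers $\Z_2$. A cocycle of Thue--Morse type will exclude the unwanted translations of $\Z_2$. Let $\psi(u)\in\Z/3$ be one minus the $2$-adic valuation of $u+1$. This is the increment of the binary digit sum.

\begin{lemma}\label{morse}
The cocycle $\psi$ is not a coboundary. If $\psi(\cdot+a)-k\psi$ is a coboundary for some $a\in\Z_2$ and $k\in\Z/3$, then $a\in\Z$. Here $\Z/3$ is regarded as a subgroup of the circle, and transfer functions are circle-valued.
\end{lemma}

\begin{proof}
Let $u^{(n)}$ be $u$ with its first $n$ digits deleted. The sum of $\psi$ along $2^n$ steps is $\psi(u^{(n)})$, whereas the corresponding sums of a coboundary tend to zero in measure. This proves the first assertion.

For the second, let $\Delta(b)$ be the measure of $\{u:\psi(u+b)\ne k\psi(u)\}$. The function $\Delta$ is continuous. It is positive for $b\ne0$, since near $u=-1-b$ the right side is constant while the left side takes all values. We have $(u+a)^{(n)}=u^{(n)}+a^{(n)}+\epsilon$, with a carry $\epsilon\in\{0,1\}$ independent of $u^{(n)}$. So $\min\{\Delta(a^{(n)}),\Delta(a^{(n)}+1)\}\to0$. Hence $a^{(n)}\equiv0$ or $-1\pmod4$ for all large $n$, and the digits of $a$ are eventually constant.
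\end{proof}

\begin{construction}
Let $\Sigma_0\subset\Sigma$ be the dense subgroup of finitely supported sequences. The group $\Gamma_0=N\rtimes\Sigma_0$ is countable, locally finite and generated by involutions. Given a code $x$, let $\Gamma=\Z/3\times\Gamma_0$ act on $\mathcal Y=\Z/3\times\Sigma\times\mathcal X_x$ as follows. The groups $\Z/3$ and $\Sigma_0$ act by left translation on their coordinates, and
\[
t(r,s,\xi)=(r,s,s^{-1}(t)\xi)\qquad(t\in N).
\]
This action is ergodic by Lemma \ref{ergodic}.

For every countable amenable group there is a cocycle of the odometer into that group whose skew product is ergodic \cite{GS}. Fix such a cocycle $c_0\colon\Z_2\to\Gamma_0$, put $c=(\psi,c_0)$, and define
\[
T_x(u,\zeta)=(u+1,c(u)\zeta)\qquad\text{on }\Z_2\times\mathcal Y.
\]
The underlying probability space is non-atomic and independent of $x$, and $x\mapsto T_x$ is Borel.
\end{construction}

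\begin{proposition}\label{transfer}
Each $T_x$ is ergodic and has height at most $\omega+1$. The isomorphisms from $T_x$ to $T_{x'}$ are exactly the compositions of a power of $T_x$ with a map
\[
(u,r,s,\xi)\mapsto(u,\ r+r_0,\ ss_0^{-1},\ S\xi),
\]
where $r_0\in\Z/3$ and $(s_0,S)\colon\mathcal X_x\to\mathcal X_{x'}$ is a twisted isomorphism.
\end{proposition}

\begin{proof}
We first show that the skew product $(u,\gamma)\mapsto(u+1,c(u)\gamma)$ on $\Z_2\times\Gamma$ is ergodic. Let $\chi$ be a nontrivial character of $\Z/3$, and suppose that $\chi(r)f(u,\gamma_0)$ is a nonzero bounded invariant function. By ergodicity for $c_0$, the functions $|f|$ and $f^3$ are constant, and right translations by $\Gamma_0$ multiply $f$ by a character whose cube is trivial. Since $\Gamma_0$ is generated by involutions, this character is trivial. Then $f$ depends only on $u$, contradicting Lemma \ref{morse}.

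If $\Phi(u,\zeta)=\Phi_u(\zeta)$ is $T_x$-invariant, then $(u,\gamma)\mapsto\Phi_u\circ\gamma$ is invariant under this skew product, hence constant. As $\Gamma$ is ergodic on $\mathcal Y$, $\Phi$ is constant. So $T_x$ is ergodic.

To bound the height, adjoin the coordinates in the following order: $u$; then $r$ and $s$; then all $y,\eta,z$ and all $b_v$ with $v$ full; then all $\theta$; then, successively for $m=1,2,\dots$, all $b_p\ne b_*$ with $m$ stars; and finally $b_*$. Each step is a compact group extension, and the tower has length $\omega+1$.

The displayed maps commute with $\Gamma$, so they are isomorphisms. Conversely, let $\mathbf S$ be an isomorphism. By ergodicity it translates $u$ by a constant $a$. The function $\Phi=\chi(r\circ\mathbf S)$ satisfies
\[
\Phi_{u+1}\circ c(u)=\chi(\psi(u+a))\,\Phi_u.
\]
So the line in $\mL^2(\mathcal Y)$ spanned by $\Phi_u\circ\gamma$ is an invariant function of $(u,\gamma)$, and is constant. Hence $\Phi_u=f(u)\Phi'$ with $|f|=1$, where $\Phi'$ is an eigenfunction of $\Gamma$ with constant cube. Its character is trivial on $\Gamma_0$. It follows that $\psi(\cdot+a)-k\psi$ is a coboundary for some $k$, so $a\in\Z$. After composing with a power of $T_x$, we may assume $\mathbf S(u,\zeta)=(u,\mathbf S_u\zeta)$.

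Now $(u,\gamma)\mapsto\gamma^{-1}\mathbf S_u\gamma$ is invariant. Thus $\mathbf S_u$ is independent of $u$ and commutes with $\Gamma$. By ergodicity of $\Gamma$ it has the form $(r,s,\xi)\mapsto(r+r_0,ss_0^{-1},S_{r,s}\xi)$. Commutation with $\Z/3\times\Sigma_0$ shows that $S_{r,s}=S$ is constant. Commutation with $N$ gives $S\circ t=s_0(t)\circ S$.
\end{proof}

\section{The obstruction and the threshold}\label{sec:obst}

\subsection{An inequality in finite height}

\begin{definition}
Let $(\X,T)$ be ergodic. A Markov operator $Q$ on $\mL^2(\X)$ is \emph{central} if it is positive semidefinite and commutes with $T$ and with the projection onto every $k$-module, for every $k\ge1$. We put $|\xi|_Q^2=2\langle(1-Q)\xi,\xi\rangle$.
\end{definition}

If $\xi$ and $\tilde\xi$ are the two copies of $\xi$ in the self-joining defined by $Q$, then $|\xi|_Q=\|\tilde\xi-\xi\|$.

Alternating projections onto two subspaces at a small positive angle move a vector slowly, but arbitrarily far towards zero. The next result rules this out for central operators in finite height. What matters is that the first constant does not depend on $n$. The induction through a tensor square follows an idea used by Ershov and Jaikin-Zapirain \cite{EJ} for nilpotent groups.

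\begin{proposition}\label{gap}
Let $C_k=2700^k$. For $k,n\in\N$ and $\tau>0$ there is a constant $c(k,n,\tau)$ with the following property. If $Q,Q'$ are central operators of an ergodic system, $A=\frac12(Q+Q')$ and $\varphi,\varphi'\in\mL^2(\mZ_k)$, then
\[
\|A^n\varphi-\varphi\|^2\le C_k\|\varphi-\varphi'\|^2+\tau\|\varphi\|^2+c(k,n,\tau)\big(|\varphi|_Q^2+|\varphi'|_{Q'}^2\big).
\]
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. All terms are additive over the decomposition (M1). So we may assume that $\varphi,\varphi'$ are bounded elements of one irreducible $k$-module $\M$, of rank $d$ over $\mZ=\mZ_{k-1}$, and that $\|\varphi\|=1$. Put $\varepsilon=\|\varphi-\varphi'\|$ and $\delta^2=|\varphi|_Q^2+|\varphi'|_{Q'}^2$. The left side is at most $1$. It therefore suffices to find $\delta_0=\delta_0(k,n,\tau)>0$ such that
\begin{equation}\label{goal}
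\|A^n\varphi-\varphi\|^2\le C_k\varepsilon^2+\tau\qquad\text{whenever }C_k\varepsilon^2\le1\text{ and }\delta\le\delta_0.
\end{equation}

\emph{Step 1: Orthogonality relations.} Let $\Av$ be the limit of the symmetric Ces\`aro means over $m\in\Z$ along a fixed free ultrafilter. For a sequence $\beta=(\beta_m)$ of functions put $\|\beta\|_*^2=d\Av\|\beta_m\|^2$, and similarly $|\beta|_Q^2=d\Av|\beta_m|_Q^2$. If the $\beta_m$ are uniformly bounded, define
\[
B_\beta=d\Av\,\overline{\beta_m}\,T^m
\]
in the weak operator topology.

Let $\hat\X$ be an extension of $\X$, not necessarily ergodic. Let $\hat\mZ\supset\mZ$ be a factor of $\hat\X$ that is relatively independent of $\X$ over $\mZ$. For bounded $\xi\in\M$ and $\zeta\in\mL^2(\hat\X)$, (M2) gives
\begin{equation}\label{schur}
\big\|\big(\E[T^m\xi\cdot\bar\zeta\mid\hat\mZ]\big)_m\big\|_*\le\|\xi\|\,\|\zeta\|.
\end{equation}
By symmetry of $\Av$, the same holds with $\xi$ and $\zeta$ interchanged. The Cauchy--Schwarz inequality and density then give, for $\hat\mZ$-measurable $\beta$,
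\begin{equation}\label{dual}
\|B_\beta\xi\|\le\|\beta\|_*\|\xi\|\qquad(\xi\in\M).
\end{equation}

Let $g_m=\E[T^m\varphi\cdot\bar\varphi\mid\mZ]$. By (M2), $B_g$ acts on $\M$ as the orthogonal projection onto $\mathbb C\varphi$. We claim that
\begin{equation}\label{contr}
0\le B_g\le1\quad\text{on $\mL^2(\mathrm Y)$, for every extension $\mathrm Y$ of $\mZ$.}
\end{equation}
For $\zeta\in\mL^2(\mathrm Y)$, let $\Phi$ be the invariant part of $\zeta\otimes\bar\varphi$ in the relatively independent joining $\mathrm Y\times_\mZ\X$. By the mean ergodic theorem,
\[
\langle B_g\zeta,\zeta\rangle=d\|\Phi\|^2,\qquad\|\Phi\|^2=\langle\zeta\otimes\bar\varphi,\Phi\rangle\le\|\zeta\|\,\|\E[\varphi\Phi\mid\mathrm Y]\|.
\]
As $\Phi$ is invariant, the last norm is unchanged when $\varphi$ is replaced by $T^m\varphi$. By \eqref{schur} with $\hat\mZ=\mathrm Y$, it is at most $d^{-1/2}\|\Phi\|$. This proves \eqref{contr}.

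\emph{Step 2: The induction hypothesis.} Define $g'$ from $\varphi'$ in the same way. By \eqref{schur}, $\|g\|_*\le1$ and $\|g-g'\|_*\le3\varepsilon$.

In the self-joining given by $Q$, let $\hat\mZ$ be generated by the two copies of $\mZ$. Since $Q=Q^*$ preserves $\mL^2(\mZ)$, each copy of $\X$ is relatively independent of $\hat\mZ$ over its own copy of $\mZ$. Hence
\[
\tilde g_m-g_m=\E\big[T^m\tilde\varphi\cdot\overline{(\tilde\varphi-\varphi)}\mid\hat\mZ\big]+\E\big[T^m(\tilde\varphi-\varphi)\cdot\bar\varphi\mid\hat\mZ\big],
\]
and \eqref{schur} gives $|g|_Q\le2|\varphi|_Q$. Likewise $|g'|_{Q'}\le2\|\varphi'\|\,|\varphi'|_{Q'}$.

Let $n'\ge1$ and $0<\tau'\le1/300$ be chosen later, and put $b_m=A^{n'}g_m\in\mL^\infty(\mZ)$. Apply the induction hypothesis to $g_m,g'_m$ and average over $m$. If $\delta_0$ is small in terms of $k$, $n'$ and $\tau'$, then $\rho=\|b-g\|_*$ satisfies
\begin{equation}\label{rho}
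\rho^2\le9C_{k-1}\varepsilon^2+\tau'+5c(k-1,n',\tau')\delta^2\le9C_{k-1}\varepsilon^2+2\tau'\le\tfrac1{100}.
\end{equation}
Since $0\le A\le1$, the spectral theorem also gives
\begin{equation}\label{binv}
|b|_Q^2+|b|_{Q'}^2\le4\max_{0\le t\le1}(1-t)t^{2n'}\le2/n'.
\end{equation}

\emph{Step 3: The operator $B=B_b$.} It leaves $\M$ invariant. We have $0\le B\le1$ on every extension $\hat\X$ of $\X$. Indeed, join a further copy $\X^\circ$ of $\X$ to $\hat\X$, using the self-joining given by $A^{n'}$, relatively independently over $\X$. Then $b_m=\E[g_m^\circ\mid\hat\X]$. So $B$ is a compression of $B_{g^\circ}$, and \eqref{contr} applies.

In the self-joining given by $Q$, for $\xi\in\M$,
\[
\widetilde{B\xi}-B\xi=B_{\tilde b-b}\,\tilde\xi+B(\tilde\xi-\xi).
\]
Applying \eqref{dual} to the second copy of $\X$, we obtain
\begin{equation}\label{step}
|B\xi|_Q\le|\xi|_Q+|b|_Q\|\xi\|.
\end{equation}
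The same holds for $Q'$.

\emph{Step 4: A vector almost fixed by both operators.} By \eqref{dual}, $B|_\M$ is within $\rho\le1/10$ of the projection onto $\mathbb C\varphi$. So it has a simple eigenvalue $\lambda\ge9/10$, and the rest of its spectrum lies in $[0,1/10]$. Let $\chi$ be a unit eigenvector for $\lambda$. From $\|B\varphi-\varphi\|\le\rho$ we get
\[
\|\varphi-\langle\varphi,\chi\rangle\chi\|\le2\rho.
\]
In particular $|\langle\varphi,\chi\rangle|$ and $|\langle\varphi',\chi\rangle|$ are at least $1/2$. For $\xi\in\M$ and $r\in\N$ we have $\|\lambda^{-r}B^r\xi-\langle\xi,\chi\rangle\chi\|\le9^{-r}\|\xi\|$. Iterate \eqref{step}, starting from $\varphi$ for $Q$ and from $\varphi'$ for $Q'$. With \eqref{binv} this gives
\[
\vartheta:=\max\{|\chi|_Q,|\chi|_{Q'}\}\le2^{r+1}\big(\delta+2r\sqrt{2/n'}\big)+8\cdot9^{-r}.
\]
Since $\|A\chi-\chi\|\le\vartheta$, we have $\|A^n\varphi-\varphi\|\le2\rho+n\vartheta$. By \eqref{rho},
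\[
\|A^n\varphi-\varphi\|^2\le72C_{k-1}\varepsilon^2+16\tau'+2n^2\vartheta^2.
\]
Choosing $r$, $n'$, $\tau'$ and $\delta_0$ in this order proves \eqref{goal}.
\end{proof}

\subsection{A relation that does not reduce}
Let $Y=(\R^2)^\N$. We call the entries of $y\in Y$ its \emph{columns}, and their first coordinates \emph{labels}. The Polish group $\mathcal G=\ell^1\rtimes\Sym(\N)$ acts continuously on $Y$ by permuting the columns and translating their second coordinates.

\begin{theorem}\label{negative}
The orbit equivalence relation of $\mathcal G$ on $Y$ is not Borel reducible to isomorphism on $\mathcal D_\omega$.
\end{theorem}

\begin{proof}
Suppose $y\mapsto T_y$ is a Borel reduction. Let $D\subset\mathcal G$ be the countable group generated by the transpositions and the rational translations of single columns. Let $\|h\|$ be the distance from $h$ to $1$ in a compatible left-invariant metric on $\Aut(\mu)$. Let $m(g,y)$ be the infimum of $\|h\|$ over all isomorphisms $h\colon T_y\to T_{gy}$.

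Enumerate $D$. By the Jankov--von Neumann theorem, choose isomorphisms $h(g,y)\colon T_y\to T_{gy}$, Baire measurable in $y$, with $\|h(g,y)\|\le m(g,y)+1/i$ if $g$ is the $i$th element of $D$. For a transposition $p$, and $y$ with distinct labels, we can arrange $h(p,py)=h(p,y)^{-1}$ by making the choice on one point of each pair $\{y,py\}$.

\emph{Step 1: Generic points.} There is a $D$-invariant dense $G_\delta$ set $C\subset Y$ with the following properties.
\begin{itemize}
\item[(C1)] The points of $C$ have distinct labels, and their columns are dense in $\R^2$. The maps $y\mapsto T_y$ and $h(g,\cdot)$, $g\in D$, are continuous on $C$.
\item[(C2)] If $(g_i,y_i)\to(1,y)$ in $D\times C$, then $m(g_i,y_i)\to0$.
\item[(C3)] If $y_i\to y$ in $C$, every projection onto a $k$-module of $T_y$ is a strong limit of projections onto $k$-modules of $T_{y_i}$.
\item[(C4)] Fix $v$ and write $p_w$ for the transposition $(v\ w)$. Suppose that $y_i\to y$ in $C$, $w_i\to\infty$, $p_{w_i}y_i\to y$, and $h(p_{w_i},y_i)\to O$ weakly. Then the same holds with $y_i=y$ and some other sequence $w_i$. In this case we call $O$ \emph{attainable} at $y$.
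\end{itemize}
It suffices to obtain each property on a comeager set. For (C1) this is standard.

Property (C2) is a variant of an argument of Hjorth \cite[Chapter 3]{Hb}. Choose isomorphisms $\Theta(y,g)\colon T_{g^{-1}y}\to T_y$ that are continuous on a comeager set $\mathcal R\subset Y\times\mathcal G$. Require the section $\mathcal R_y$ to be comeager for $y\in C$. Take $f\in\mathcal R_y$, and $f_i\in\mathcal R_{y_i}\cap g_i^{-1}\mathcal R_{g_iy_i}$ with $f_i\to f$. Then $\Theta(g_iy_i,g_if_i)\Theta(y_i,f_i)^{-1}$ is an isomorphism $T_{y_i}\to T_{g_iy_i}$, and it tends to $1$.

For (C3), the set of $y$ such that $T_y$ has a $k$-module projection in a given basic open set is analytic by (M3). So we can make all these sets relatively open in $C$.

For (C4), fix $v$, $w_0$, a basic open set $U\subset Y$ and a basic weakly open set $\mathcal O$ of contractions. The set of $y$ such that $p_wy\in U$ and $h(p_w,y)\in\mathcal O$ for some $w\ge w_0$ is relatively open by (C1). Removing the boundaries of these countably many sets makes them relatively closed, which gives (C4).

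\emph{Step 2: Large translations with small isomorphisms.} We claim the following. For $y\in C$, $n_0\in\N$ and a neighborhood $\mathcal W$ of $1$ in $\Aut(\mu)$, there are $g\in D$ and an isomorphism $T_y\to T_{gy}$ in $\mathcal W$, such that $g$ acts trivially on the first $n_0$ columns and its translation part has norm at least $1$.

Choose $\alpha>0$ and a unit vector $\varphi$ in a finite direct sum of copies of $\mL^2(\mu)$ such that $\mathcal W$ contains every $h$ with $\operatorname{Re}\langle h\varphi,\varphi\rangle>1-7\alpha$. Then make the following choices in order.
\begin{itemize}
\item As $T_y\in\mathcal D_\omega$, there is a finite $k$ such that $\varphi$ is within $\alpha$ of its projection onto $\mL^2(\mZ_k)$.
\item By (C2) there is a rational $t>0$ such that, for all large $v$, the translation $r_v$ of column $v$ by $t$ satisfies $C_k\|h(r_v,y)\varphi-\varphi\|^2\le\alpha^2$.
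\item Take $n$ such that at least half of the words of length $n$ in two letters change letter at least $1/t$ times. Take $\delta>0$ with $2c(k,n,\alpha^2)\delta^2\le\alpha^2$.
\item We have $r_vy\to y$ as $v\to\infty$. By (C2) we can fix a large $v>n_0$ such that $\|h(p_w,y')\varphi-\varphi\|\le\delta/2$ for all $w>v$ and for both \emph{base points} $y'\in\{y,r_vy\}$.
\end{itemize}

Let $y'$ be a base point. Its columns are dense, so there is a sequence of $w\to\infty$ along which $p_wy'\to y'$ and $P_w=h(p_w,y')^{-1}$ converges weakly to a Markov operator $O$. Then $O$ commutes with $T_{y'}$, and $|\varphi|_{O^*O}\le\delta$. The operator $O^*$ is attainable at $y'$. Since $P_w=h(p_w,p_wy')$, so is $O$, by (C4).

The operator $O^*O$ is central for $T_{y'}$. Indeed, let $e$ be the projection onto a module of $T_{y'}$, and let $e_w\to e$ be as in (C3) for the points $p_wy'$. The operators $P_we_wP_w^{-1}$ are module projections of $T_{y'}$. By (M1), a subsequence converges strongly to a projection $e'$. Thus $Oe=e'O$, and $O^*Oe=O^*e'O=eO^*O$.

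Let $O$ and $O'$ be the operators obtained at $y$ and at $r_vy$, and let $R=h(r_v,y)$. Put
\[
Q=O^*O,\qquad Q'=R^{-1}O'^*O'R,\qquad\varphi'=R^{-1}\varphi.
\]
Both $Q$ and $Q'$ are central for $T_y$, and $|\varphi|_Q,|\varphi'|_{Q'}\le\delta$. Apply Proposition \ref{gap} componentwise to the projections of $\varphi$ and $\varphi'$ onto $\mL^2(\mZ_k)$. It gives
\[
\|A^n\varphi-\varphi\|\le\sqrt3\,\alpha+\alpha\le3\alpha.
\]
Now $A^n$ is the average of all words of length $n$ in $Q,Q'$, and each word is a contraction. So some word $\Pi$ with at least $1/t$ changes of letter satisfies $\operatorname{Re}\langle\Pi\varphi,\varphi\rangle\ge1-6\alpha$. Expand $\Pi$ and cancel adjacent factors $RR^{-1}$. At least $1/t$ factors $R^{\pm1}$ remain, and any two are separated by attainable operators. Each factor leads from a base point to a base point, and consecutive factors match.

We replace the factors by isomorphisms, working from the one applied last to the one applied first. Suppose the later factors have been replaced by isomorphisms $h'(y'')\colon T_{y''}\to T_{g'y''}$, with $g'\in D$ fixed, that depend continuously on $y''\in C$. A factor $R$ or $R^{-1}$ is replaced, without error, by $h(r_v,\cdot)$ or $h(r_v,r_v^{-1}\cdot)^{-1}$. If the factor $O''$ is attainable at the base point $y'$, then
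\[
h'(p_wy')\,h(p_w,y')\to h'(y')\,O''\quad\text{weakly}
\]
along a sequence of $w\to\infty$. So we may replace it by $h(p_w,\cdot)$, with arbitrarily small weak error and with a value $w>v$ not used before.

In the end we obtain an isomorphism $T_y\to T_{gy}$ in $\mathcal W$, where $g$ is a product of factors $r_v^{\pm1}$ and of transpositions $p_w$ with distinct $w$. Between any two factors $r_v^{\pm1}$, a new column is moved into position $v$. So $g$ translates at least $1/t$ different columns by $\pm t$. This proves the claim.

\emph{Step 3: Passing to the limit.} Start with $y_0\in C$. Use Step 2 repeatedly to obtain $y_{i+1}=g_iy_i$ and isomorphisms $h_i\colon T_{y_i}\to T_{y_{i+1}}$. Let $g_i$ act trivially on an initial segment containing all columns involved in $g_0,\dots,g_{i-1}$. Since $C$ is a $G_\delta$ set, we can take these segments so long that $y_i$ converges to a point $y_\infty\in C$. Take $h_i$ so close to $1$ that $h_i\cdots h_0$ converges in $\Aut(\mu)$. By (C1), the limit is an isomorphism $T_{y_0}\to T_{y_\infty}$.

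However, the labels determine which column of $y_\infty$ corresponds to which column of $y_0$, and the translations of these columns are not summable. So $y_0$ and $y_\infty$ lie in different orbits, a contradiction.
\end{proof}

\subsection{The threshold}
We can now combine the results.

\begin{theorem}\label{main}
Let $\alpha$ be a countable ordinal.
\begin{itemize}
\item[(a)] {\normalfont(Completeness)} If $\alpha>\omega$, isomorphism of ergodic transformations of height at most $\alpha$ is a complete orbit equivalence relation. In particular, isomorphism of arbitrary measure-preserving transformations is Borel reducible to it.
\item[(b)] {\normalfont(Sharpness)} If $\alpha\le\omega$, it is not complete. It then lies strictly below isomorphism of ergodic transformations of height at most $\omega+1$.
\item[(c)] {\normalfont(Centralizers)} Every Polish group is a topological quotient of the centralizer of an ergodic transformation of height at most $\omega+1$.
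\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{codes} and Propositions \ref{twisted} and \ref{transfer}, the map $\kappa\mapsto T_{x(\kappa)}$ is a Borel reduction of the orbit equivalence relation of $G_0$ on $K$ to isomorphism on $\mathcal D_{\omega+1}$. This proves (a). Assertion (b) follows from (a) and Theorem \ref{negative}.

For (c), realize the given group as the stabilizer $L$ of a point $\kappa\in K$. By Proposition \ref{transfer}, an element of the centralizer of $T_{x(\kappa)}$ determines a twisted isomorphism $(s,S)$. Send it to $\varpi(\lim_ns_n)$. This is a Borel homomorphism. It takes values in $L$ by parts (b) of Proposition \ref{twisted} and Theorem \ref{codes}, and it is onto $L$ by parts (a). A surjective Borel homomorphism between Polish groups is continuous and open.
\end{proof}

\begin{remark}
Part (a) shows that, in the sense of Borel reducibility, the non-ergodic isomorphism problem reduces to the ergodic one. The proof of (b) uses ergodicity in the case $k=0$ of Proposition \ref{gap}. It does not cover non-ergodic systems whose components have finite height, and it does not compare the finite heights with one another.
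\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} H. Becker and A. S. Kechris, \emph{The Descriptive Set Theory of Polish Group Actions}, Cambridge University Press, 1996.

\bibitem{BF} F. Beleznay and M. Foreman, \emph{The complexity of the collection of measure-distal transformations}, Ergodic Theory Dynam. Systems 16 (1996), 929--962.

\bibitem{OP} J. Buzzi, N. Chandgotia, M. Foreman, S. Gao, F. Garc\'ia-Ramos, A. Gorodetski, F. Le Ma\^itre, F. Rodr\'iguez-Hertz and M. Sabok, \emph{Open questions in descriptive set theory and dynamical systems}, arXiv:2305.00248.

\bibitem{DDS} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{The Borel complexity of conjugacy for minimal compact systems}, arXiv:2612.11836.

\bibitem{Di} L. Ding, \emph{On surjectively universal Polish groups}, Adv. Math. 231 (2012), 2557--2572.

\bibitem{Ed} N. Edeko, \emph{On the isomorphism problem for non-ergodic systems with discrete spectrum}, arXiv:1711.05452.

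\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem{Fo} M. Foreman, \emph{The complexity of the structure and classification of dynamical systems}, arXiv:2203.10655.

\bibitem{FRW} M. Foreman, D. J. Rudolph and B. Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. 173 (2011), 1529--1586.

\bibitem{FW} M. Foreman and B. Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. 6 (2004), 277--292.

\bibitem{Fu} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.

\bibitem{GS} V. Ya. Golodets and S. D. Sinel'shchikov, \emph{Locally compact groups appearing as ranges of cocycles of ergodic $\Z$-actions}, Ergodic Theory Dynam. Systems 5 (1985), 47--57.

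\bibitem{HvN} P. R. Halmos and J. von Neumann, \emph{Operator methods in classical mechanics, II}, Ann. of Math. 43 (1942), 332--350.

\bibitem{Hb} G. Hjorth, \emph{Classification and Orbit Equivalence Relations}, American Mathematical Society, 2000.

\bibitem{Hj} G. Hjorth, \emph{On invariants for measure preserving transformations}, Fund. Math. 169 (2001), 51--84.

\bibitem{Kw} J. Kwiatkowski, \emph{Classification of non-ergodic dynamical systems with discrete spectra}, Comment. Math. Prace Mat. 22 (1981), 263--274.

\bibitem{LL} M. Lema\'nczyk and E. Lesigne, \emph{Ergodicity of Rokhlin cocycles}, J. Anal. Math. 85 (2001), 43--86.

\bibitem{vN} J. von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann. of Math. 33 (1932), 587--642.

\bibitem{Pe} V. Pestov, \emph{The isometry group of the Urysohn space as a L\'evy group}, arXiv:math/0509402.

\bibitem{Sa} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995), 585--617.

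\bibitem{Us} V. V. Uspenskij, \emph{On the group of isometries of the Urysohn universal metric space}, Comment. Math. Univ. Carolin. 31 (1990), 181--182.

\bibitem{Zi} J. Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. 291 (2016), 635--645.

\bibitem{Z1} R. J. Zimmer, \emph{Extensions of ergodic group actions}, Illinois J. Math. 20 (1976), 373--409.

\bibitem{Z2} R. J. Zimmer, \emph{Ergodic actions with generalized discrete spectrum}, Illinois J. Math. 20 (1976), 555--588.

\end{thebibliography}

\end{document}
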